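# Dynamic Convex Hulls and Proximity Queries in Nearly Logarithmic Worst-Case Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how to maintain $n$ points in the plane under insertions and deletions so that extreme-point and tangent queries on their convex hull take $O(\log n)$ time. We give a deterministic linear-space data structure in which every update takes
$$O\big(\log n\,\log\log n\,(\log\log\log n)^2\big)$$
time in the worst case. To our knowledge, this is the first improvement on the $O(\log^2 n)$ worst-case bound of Overmars and van Leeuwen from 1981. The faster structures found since then are all amortized.

The same bounds hold for point location in nearest- and farthest-point Voronoi diagrams along a fixed line. They also hold for deciding whether the nearest or farthest site from an arbitrary query point lies within a fixed distance.

## 1 Introduction

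Algorithms that simplify a polygonal chain repeatedly ask which vertex is farthest from a candidate line or segment. Daescu et al. [DMSW06] reduced the segment version to halfplane farthest-point queries. Aronov et al. [ABD+18] answered those in $O(\log n)$ time by maintaining a farthest-point Voronoi diagram as points arrive. Their work raises a broader question: how cheaply can a Voronoi diagram be kept searchable in logarithmic time while its sites change?

The most basic case is the part of the diagram at infinity. The sites with nonempty farthest-point cells are the vertices of the convex hull, and locating a point at infinity is an extreme-point query. This leads to the following classical problem.

**Problem 1 (Dynamic Planar Convex Hull).** *Maintain a planar point set under insertions and deletions, subject to these queries: find the extreme point in a given direction; decide whether a given point is inside the hull, and find the tangents from it if not; find the neighbors of a hull vertex.*

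Overmars and van Leeuwen [OvL81] achieved $O(\log n)$ query time and $O(\log^2 n)$ worst-case update time. Later progress has concerned the *amortized* update time. It fell to $O(\log^{1+\varepsilon}n)$ [Cha01], then to $O(\log n\log\log n)$ [BJ00, KTT01], and finally to the optimal $O(\log n)$ of Brodal and Jacob [BJ02]. Logarithmic worst-case time is known for restricted updates, such as insertions alone [Pre79]. For arbitrary updates, the worst-case question is the part of Problem 12 of the Open Problems Project [TOPP] that Brodal and Jacob left open. As far as we know, the bound there has remained $O(\log^2 n)$.

In this paper we close this gap up to a factor of $(\log\log n)^{1+o(1)}$. We transform any structure with logarithmic query time and worst-case update time $U(n)$ into one with logarithmic query time and worst-case update time $O(\log n\cdot U(\log^{O(1)}n))$. Two applications to the structure of [OvL81] give the bound in the abstract. The hull is represented only implicitly, and the constants are large.

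The structure of [OvL81] stores a bridge at each node of a balanced tree. One update can destroy $\log n$ bridges, each of which costs a binary search. We replace each bridge by a *thick bridge*, which rests on polylogarithmically many points on each side. A thick bridge survives many updates, so its successor can be prepared in the background.

Several ingredients are borrowed. Conflict lists that withstand many deletions appear in [AM95, Cha10], and bootstrapping on secondary structures of polylogarithmic size appears in [Cha01, BJ02]. We also use partition trees, parametric search, path copying and global rebuilding. The term "Transform" follows [ABD+18].

**Dynamic Voronoi diagrams.** For unrestricted nearest- and farthest-neighbor queries, Chan [Cha10, Cha20] obtains $O(\log^2 n)$ query time with polylogarithmic amortized updates; see also Wang [Wan26]. Iacono and Nekrich [IN25] obtain $O(\log n)$ nearest-neighbor queries under insertions. We do not improve on these results for unrestricted queries.

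We do obtain our worst-case bounds for two restricted forms. In the first, the query point lies on a fixed line. In the second, the query point is arbitrary and its nearest or farthest distance is compared with a fixed tolerance, as happens in line simplification. The best worst-case update time we know of for either form is $O(\log^2 n)$, by [OvL81] and its extension to pseudolines [ACHM22].

## 2 A Simple Data Structure

This section describes the structure and its queries. The rest of the paper shows how to maintain it.

We work on the real RAM and in the dual, where a point $(a,b)$ becomes the line $y=ax+b$. As usual, we assume general position: the current lines have distinct slopes, and no three are concurrent. Logarithms are binary.

**Definition 2.** An *envelope structure with update time $U$* deterministically maintains a set $S$ of $m$ lines in $O(m)$ space, with worst-case time $U(m)$ per insertion or deletion. It answers the following queries in $O(\log m)$ worst-case time.

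- **Lowest$(x)$:** Return a line of $S$ that is lowest at abscissa $x$.
- **Clip$(g)$:** Given a line $g$, return the interval $I(g)=\{x: g(x)\le \ell(x)\text{ for all }\ell\in S\}$, with the lines that determine its finite ends.

We assume that $U$ is nondecreasing and that $U(m)\ge\log m$.

Two envelope structures, for the lower and upper hull, solve Problem 1. Lowest gives extreme points. Clip gives the tangents through the point dual to $g$, and that point is interior exactly when both intervals are empty. The structure of [OvL81] is an envelope structure with update time $O(\log^2 m)$.

For now, suppose that $S$ starts empty and receives at most $N$ updates, where $N$ exceeds a suitable constant. Put
$$L=\lceil\log N\rceil,\qquad k=L^C,$$
where $C$ is a large integer constant fixed in Section 4.

We use a binary tree in which each node $v$ owns an interval of slopes, and the root owns all slopes. Let $S(v)$ be the set of current lines with slope in the interval of $v$. An internal node divides its interval between a child $v^-$, which gets the smaller slopes, and a child $v^+$.

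**Definition 3.** A *thick bridge* at an internal node $v$ is of one of two kinds.

- A *proper* bridge is a point $z_v=(x_v,y_v)$ together with a *list* for each child. The list consists of all lines of that child passing on or below $z_v$, and it must have between $k$ and $10k$ lines. For $x<x_v$ the child $v^+$ is *near* and $v^-$ is *far*. For $x>x_v$ the roles are reversed. For $x=x_v$ either choice is allowed.
- A *trivial* bridge declares one child far and the other near for every $x$. The far child's list consists of all its lines, of which there must be at most $10k$.

**Lemma 4.** *For a proper bridge and any $x$, every line of the near list is strictly lower at $x$ than every unlisted line of the far child. Hence, for either kind of bridge, every lowest line of $S(v)$ at $x$ belongs to the near child or to the far list.*

*Proof.* A listed line is strictly lower than an unlisted one at $x_v$. If $x\le x_v$, the near line also has the larger slope, so it stays lower at $x$. The case $x\ge x_v$ is symmetric. The second claim follows because the near list is nonempty, and because a trivial bridge has no unlisted far line. ∎

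Searching one list per level would be slightly too slow, so we search several together. The tree is shaped like a B-tree. Its internal nodes are grouped into *pages*, and each page is a balanced binary tree with between $L$ and $2L$ subtrees hanging from it. The root page may have fewer. There are at most $N+1$ leaves, so the tree has at most $h=O(L)$ levels, and a downward path meets $O(L/\log L)$ pages.

Each page has a *pool*. This is an envelope structure holding the lines of all lists in the page, and possibly other lines of $S$. Each leaf $v$ has a pool holding $S(v)$. Every pool will have at most $kL^3$ lines.

Each proper bridge also keeps its listed lines in a heap ordered by height at $x_v$. The minimum $e_v$ of this heap is a lowest line of $S(v)$ at $x_v$.

**Lemma 5.** *If every internal node has a thick bridge, then Lowest and Clip take $O(L)$ time.*

*Proof.* For Lowest$(x)$, descend through near children and query the pools of the pages and the leaf encountered. By Lemma 4, one of these pools contains a lowest line of $S$. There are $O(L/\log L)$ pools, each costing $O(\log L)$.

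For Clip$(g)$, suppose that $I(g)$ is nonempty and has a finite right end $r$. Let $\ell$ determine this end, so that $\ell$ has smaller slope than $g$ and is lowest at $r$. While $\ell\in S(v)$, we can compare $r$ with $x_v$ in constant time:

- If $g(x_v)\le e_v(x_v)$, then $g(x_v)\le \ell(x_v)$, so $r\ge x_v$.
- Otherwise, since $g(r)\le e_v(r)$, we have $r<x_v$ if $e_v$ has smaller slope than $g$, and $r>x_v$ if not.

By Lemma 4, the descent guided by this rule meets a pool containing $\ell$. Make a symmetric descent for the left end, and let $J$ be the intersection of the Clip intervals of all pools met.

Always $J\supseteq I(g)$, and $J=I(g)$ if $I(g)$ is nonempty. So if $J$ is nonempty, one Lowest query at a point of $J$ tells whether $I(g)$ equals $J$ or is empty. ∎

## 3 Ledgers

Finding a new thick bridge takes many counting queries, so each must cost much less than $k$. We therefore also store each list, and the set of each leaf, in a structure that supports approximate counting.

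**Definition 6.** A *ledger* maintains a set $W$ of lines that starts empty and receives at most $kL^3$ insertions in total. Besides insertions and deletions, it supports the following queries on any saved version.

- **Sketch:** Return a set of lines with nonnegative weights. For every point $p$, the weight on or below $p$ must differ by at most $3k/L^4$ from the number of lines of $W$ on or below $p$.
- **Report$(p)$:** Return the lines of $W$ on or below $p$.

We use the following consequence of the partition theorem [Mat92]. There is a constant $\rho$ such that any $m$ planar points can be split, deterministically in $O(m)$ time, into at most $\rho$ parts, each enclosed in a cell of constant complexity. For every halfplane, the parts whose cells it *cuts* (neither contains nor misses) have at most $m/2$ points in total. A set of at most $\rho$ points is simply split into singletons.

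The same statement holds for any family of planar semialgebraic ranges of bounded complexity in place of halfplanes [AM94].

**Theorem 7.** *There is a constant $c_0$, independent of $C$, such that for large enough $C$ a ledger supports updates in $O(\log L)$ worst-case time, Sketch in $O(L^{c_0})$ time, and Report in $O(L^{c_0}+k/L^4+t)$ time, where $t$ is the output size.*

*Its space is $O(k)$ plus a constant per insertion. Keeping a version that is at most $k$ updates old takes $O(k\log L)$ extra space.*

*Proof.* Group the insertions chronologically into *batches* of $\beta=k/L^4$. There are at most $L^7$ batches. When a batch fills, view its surviving lines as points and apply the partition recursively to depth $d=\lceil 7\log L\rceil$. This takes $O(\beta\log L)$ time and produces at most $\rho^d=L^{O(1)}$ *classes*.

Each class stores its $d$ enclosing cells, one original member as a representative, and a balanced tree of its current members.

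We spread this work over the next $\beta$ insertions. Meanwhile the batch stays *raw*, stored as a single balanced tree. Deletions are applied both to the raw tree and to the class trees under construction, and lines already deleted are never added to the latter. At most two batches are raw at any time.

The lines on or below a point $p$ correspond to the points in a halfplane. Call a class *undecided* if this halfplane cuts all its enclosing cells. The undecided classes of one batch have at most $2^{-d}\beta\le\beta/L^7$ members, so there are at most $\beta$ such members over all batches. In every other class, the members and the representative are either all inside the halfplane or all outside it.

Sketch returns the representatives, weighted by the current class sizes. Only undecided classes and raw batches contribute error, at most $3\beta$ in all. Report tests the cells of every class, outputs the classes inside the halfplane, and scans the undecided classes and raw batches.

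Batches, and the classes within a batch, are kept in balanced trees. All these trees are updated by path copying [DSST89], so a version is saved by keeping one pointer. An ordinary dictionary locates the batch and class of a line.

Every tree has polylogarithmic size, so an update costs $O(\log L)$. During $k$ updates we replace $O(k\log L)$ tree nodes and discard raw batches of total size $O(k)$. This gives the last claim. ∎

## 4 Rebuilding a Thick Bridge

A *snapshot* of a subtree consists of its bridges, its ledgers and the sizes $|S(w)|$ of its nodes at one moment. We show that snapshots of the two children suffice to compute a fresh bridge, with room to spare on both sides of the size limits.

**Theorem 8.** *Suppose we are given simultaneous snapshots of the subtrees of $v^-$ and $v^+$, in which every internal node has a thick bridge. In $O(k)$ time we can compute one of the following for $v$, together with its lists: a trivial bridge whose list has fewer than $8k$ lines, or a proper bridge whose lists each have between $3k$ and $7k+1$ lines.*

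*Proof.* We first describe a test that runs at one abscissa $x$, and then search for an abscissa where it succeeds. Heights below are measured at $x$.

**Quantiles.** Let $F$ be a family of $O(L^2)$ ledgers storing disjoint sets. The union of their sketches has error $O(k/L^2)\le k/4$. Scan the sketch lines by increasing height, and let $Q(F,t)$ be the height at which the accumulated weight first reaches $t$. Then:

1. At least $t-k/4$ lines of $F$ have height at most $Q(F,t)$.
2. If at least $t+k/4$ lines of $F$ have height at most $y$, then $Q(F,t)$ exists and is at most $y$.

**The cover.** Fix a child $u$ of $v$, and let $\lambda_j(x)$ be the height of the $j$th lowest line of $S(u)$. We find $O(L^2)$ disjoint ledgers that contain every line of $S(u)$ of height at most $\lambda_{8k}(x)$. If $|S(u)|<8k$, they will contain all of $S(u)$.

The *path family* of a node consists of the far lists met when descending from it through near children, together with the set at the final leaf. Start with $F$ equal to the path family of $u$.

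A *gate* is a node with a proper bridge whose far list is currently in $F$. To *open* a gate is to replace its far list by the path family of its far child. The sets in $F$ remain disjoint, and every line of $S(u)$ missing from $F$ is an unlisted far line of some gate.

The *key* of a gate $w$ is $Q(\{X\},k/2)$, where $X$ is its near list. By (1), at least $k/4$ lines of $S(w)$ have height at most the key. Since $|X|\ge k$, (2) shows that the key is at most the height of the highest line of $X$. By Lemma 4, every unlisted far line of $w$ is therefore strictly above the key.

Repeatedly open a gate of smallest key, until no gate remains or $32h$ gates have been opened. In the first case $F$ contains all of $S(u)$, and we return it.

In the second case, let $y$ be the largest key of an opened gate. Return $F$ as it was just before that gate was opened. At that moment every gate had key at least $y$, so $F$ contained every line of height at most $y$. Moreover, 32 of the opened gates lie on the same level, and so have disjoint sets of lines. Each contributes $k/4$ lines of height at most $y$. Hence $|S(u)|\ge 8k$ and $y\ge\lambda_{8k}(x)$.

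In both cases $F$ has at most $(32h+1)h=O(L^2)$ members.

If either child has fewer than $8k$ lines, we enumerate its cover at any abscissa and return a trivial bridge. From now on, assume that both children have at least $8k$ lines.

**The test.** For each child, compute its cover $F$ and the heights $a=Q(F,3.5k)$ and $b=Q(F,6.5k)$. By (1) and (2),
$$\lambda_{3k}\le a\le\lambda_{4k},\qquad \lambda_{6k}\le b\le\lambda_{7k}.$$
We use superscripts $+$ and $-$ to distinguish the children.

The test *succeeds* if $[a^+,b^+]$ and $[a^-,b^-]$ intersect. In that case, consider the point $z=(x,\max(a^+,a^-))$. Each child has at least $3k$ lines on or below $z$, and by general position at most $7k+1$.

To see what a failure tells us, define
$$\Delta(x)=\lambda^+_{5k}(x)-\lambda^-_{5k}(x).$$
This function is continuous and piecewise linear. Each piece has positive slope, because all slopes in $v^+$ exceed all slopes in $v^-$. So $\Delta$ has a unique zero $x^*$.

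If $b^+<a^-$, then $\Delta(x)<0$ and $x<x^*$. If $b^-<a^+$, then $x>x^*$. Thus the test either succeeds or reveals the side of $x$ on which $x^*$ lies. In particular, it succeeds at $x^*$.

**The search.** The test runs in time $T=O(L^{c_1})$, where $c_1$ does not depend on $C$. It uses $x$ only to compare it with stored abscissas and to compare the heights of two lines.

We apply parametric search [Meg79], simulating the test at $x^*$ while maintaining an open interval $J$ that contains $x^*$. When the outcome of a comparison changes at a point of $J$, we run the test at that point. Either it succeeds and we stop, or it shrinks $J$ and resolves the comparison.

If the simulation ends, then the test takes the same branches throughout $J$ as at $x^*$, so it succeeds at any point of $J$. The total time is $O(T^2)$. We fix $C\ge 2c_1$, large enough for Theorem 7, so this is $O(k)$.

Finally, we obtain the lists by calling Report$(z)$ on the ledgers of the two covers. These ledgers are disjoint, so the cost is $O(L^2(L^{c_0}+k/L^4)+k)=O(k)$. ∎

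## 5 Transformations

We now schedule the rebuilding so that no update has to wait for it.

**Transform 9.** *There is an absolute constant $c$ such that, from any envelope structure with update time $U$, we can construct an envelope structure with update time $O(\log n\cdot U(\log^c n))$.*

*Proof.* We maintain the structure of Section 2, using the given envelope structure for the pools. Put $\mu=U(kL^3)$. Adding a line to a list or leaf, or removing one, costs $O(\mu)$. This includes the ledger, heap and pool.

An update *passes through* the nodes whose intervals contain its slope. It changes the set of one leaf and the lists of these nodes, and membership in a list is decided in constant time. Each inserted line receives a fresh record, which is flagged when the line is deleted.

A page counts, for each line in its pool, the lists that hold it. A line leaves the pool when this count falls to zero. A deleted line leaves the pools on its path immediately. Hence pools contain only current lines.

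**Snapshots.** Each node has an immutable record containing $|S(v)|$, its bridge, the current versions of its ledgers, and pointers to its children's records. An update creates new records, bottom-up, for the nodes it passes through. A snapshot is then a single pointer. Pools and heaps are not part of snapshots.

**Phases.** For each internal node $v$, divide the updates passing through $v$ into *phases* of $k$ updates. During each phase, $v$ runs the following job.

1. Apply Theorem 8 to snapshots taken at the start of the phase. Meanwhile, log the insertions passing through $v$.
2. Create empty lists for the new bridge. From now on, apply the updates passing through $v$ to these lists as well.
3. Insert into these lists the lines found in step 1 and the logged lines that belong in them. Skip any line that has been flagged.
4. Decrement the pool counts of the unflagged lines in the lists retired at the end of the previous phase.

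The job takes $O(k\mu)$ time. Each update passing through $v$ advances it by $O(\mu)$ steps, so that it finishes within the phase. At the end of the phase, the new bridge replaces the old one, whose lists are frozen and retired.

When a bridge is installed, its lists contain exactly the lines required by Definition 3. It is retired at most $2k$ updates of $v$ after its snapshot. By Theorem 8, proper lists thus always have between $k$ and $9k+1$ lines, and trivial lists have fewer than $10k$.

So every installed bridge is a thick bridge, which is also what Theorem 8 requires of later snapshots. A list receives $O(k)$ insertions in its life, and the pool of a page has $O(Lk)$ lines.

**Rounds.** It remains to keep the leaves small and the tree balanced. Initially the tree is one empty leaf. Divide the whole update sequence into *rounds* of $R=kL$ updates.

The *load* of a leaf is the number of updates in its interval since the start of the round that created it. At the start of each round, choose a leaf of maximum load, using a priority queue. During the round we replace it by a new leaf. If it holds more than $B$ lines, we replace it instead by two leaves, split at the median slope. The threshold $B$ is fixed below.

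We use the following zeroing lemma [DS87]: if each round adds a total of $R$ to $M$ counters, initially zero, and a largest counter is then reset, no counter ever exceeds $O(R\log M)$.

Take one counter for every leaf ever created, so that $M=O(N)$. Credit the updates of a round to the replacements rather than to the chosen leaf. A chosen leaf remains in use for only one more round. Hence every leaf receives at most $A=O(RL)$ updates in its life.

Set $B=4A=\Theta(kL^2)$, taking $A=\Theta(RL)$. By induction, every leaf starts with at most $B$ lines, and a leaf created by a split starts with at most $3B/4$. So a leaf receives at most $B+A\le kL^3$ insertions, as ledgers and pools require.

Consider the sum over all leaves of $\max(0,|S(v)|-3B/4)$. An insertion raises it by at most one, and a split lowers it by at least $B/4$. The tree therefore has $O(1+N/B)$ nodes.

**Replacing a leaf.** Perform the B-tree change on a copy of the path to the chosen leaf. Each page on this path is replaced by one or two new pages, and a new root page may be added. All other subtrees are shared. This creates $O(L^2)$ *pending* nodes.

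First lay out the pending nodes and their slope intervals. Next fill the new leaves from a snapshot of the old leaf, logging updates and skipping flagged lines as in steps 1–3. Then give the pending internal nodes their first bridges by steps 1–3, one node at a time, bottom-up.

As soon as a pending internal node has a bridge, it begins its ordinary phases. Updates are applied to pending nodes just as to current ones. The pending nodes containing a given slope lie on one path from the new root, so an update passes through $O(L)$ nodes in all.

The replacement costs $O(B\mu+L^2k\mu)=O(RL\mu)$. Every update, wherever it falls, advances it by $\Theta(L\mu)$ steps, so that it finishes within the round. At this rate each first bridge is built within $k$ updates. It is retired after one further phase, so the size bounds above apply to it too.

At the end of the round we switch to the new root and discard the old path.

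**Time and space.** An update spends $O(\mu)$ time at each of $O(L)$ nodes and $O(L\mu)$ time on the replacement. Its worst-case cost is thus $O(L\mu)$. Queries use the current root and take $O(L)$ time by Lemma 5.

Apart from snapshots, each node uses $O(B)$ space. The descendants of a node never change identity, because a replacement copies the entire path. So a node appears only in snapshots held by its $O(L)$ current or pending ancestors, and in the one used to replace a leaf.

An ancestor's snapshot costs $O(k)$ extra space per internal node. It costs $O(k\log L)$ per leaf by Theorem 7, since it is at most $k$ updates old there. The total is $O(kL\log L)=O(B)$ per node, and hence $O(N)$ overall. Unreachable records are recycled by lazy reference counting [Wei63], at constant worst-case cost per allocation.

**Removing the bound $N$.** We use global rebuilding [Ove83]. When the set has $n$ lines, start an empty second structure with $N=2n$. Apply each of the next $n/4$ updates to both structures, and with each one copy up to four surviving old lines into the second. Then switch to the second structure and repeat.

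Each structure receives at most $N$ updates, and $N=\Theta(n)$ throughout its life. Sets of constant size are handled directly. ∎

Applying Transform 9 to the structure of [OvL81] gives update time $O(\log n\,(\log\log n)^2)$. Applying it once more gives our main result.

**Corollary 10.** *There is a deterministic $O(n)$-space data structure for Problem 1 with $O(\log n)$ worst-case query time and $O(\log n\,\log\log n\,(\log\log\log n)^2)$ worst-case update time.*

For proximity queries we need curves other than lines. Call a family of curves $y=\varphi(a,x)+b$ *linelike* if it meets two conditions:

- The function $\varphi$ is continuous and semialgebraic of constant complexity.
- For $a<a'$, the difference $\varphi(a',x)-\varphi(a,x)$ increases strictly from $-\infty$ to $+\infty$ as a function of $x$.

We assume that the crossing of two such curves can be computed in constant time.

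**Transform 11.** *Transform 9 also holds for any linelike family, when only Lowest queries are required.*

*Proof.* Call $a$ the slope of a curve. Outside the Clip query, we used straightness in three ways.

First, Lemma 4 and the existence and uniqueness of $x^*$ use only that the difference of two curves with distinct slopes is strictly monotone and unbounded in both directions. Second, parametric search needs each comparison to change its outcome at no more than one computable abscissa. Both properties hold by definition.

Third, Theorem 7 uses that the curves on or below $(x,y)$ correspond to a halfplane. They now correspond to the range $b\le y-\varphi(a,x)$, to which the partition of [AM94] applies. ∎

Linelike curves are pseudolines. For these, [ACHM22] gives a linear-space structure with $O(\log n)$ time for Lowest and $O(\log^2 n)$ worst-case update time. Two applications of Transform 11 therefore give the bounds of Corollary 10 for every linelike family.

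**Corollary 12.** *Within the bounds of Corollary 10, we can maintain a planar set of sites subject to the following queries.*

*(a) Find the site farthest from a query line.*

*(b) Find the nearest or farthest site from a query point on a fixed line.*

*(c) For a fixed radius and an arbitrary query point $q$, decide whether all sites lie within that radius of $q$.*

*(d) For a fixed radius and an arbitrary query point $q$, decide whether some site lies within that radius of $q$. This part uses the floor function.*

*Proof.* Part (a) takes two extreme-point queries. For (b), let the fixed line be the $x$-axis. The squared distance from $(x,0)$ to the site $(a,b)$ is $x^2+(-2ax+a^2+b^2)$. So the query asks for the lowest or highest of a set of lines.

For (c) and (d), scale the radius to 1, put $t_0=\sqrt3/2$, and define
$$f(t)=\begin{cases}-\sqrt{1-t^2}, & |t|\le t_0,\\[2pt] -\tfrac12+\sqrt3\,(|t|-t_0)+\tfrac12(|t|-t_0)^2, & |t|>t_0.\end{cases}$$
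This function is strictly convex with unbounded derivative, so both $f(x+a)+b$ and $-f(x-a)+b$ are linelike families. We can therefore maintain the lowest and the highest of the curves $y=f(x-p_x)+p_y$ over the sites $p$.

Let $E$ be the convex region on or above the graph of $f$. It contains the unit disk, because the lower unit semicircle has second derivative at least 1. It coincides with the disk inside the cone of directions within $60^\circ$ of straight down. Also, $q-p\in E$ exactly when $q$ is on or above the curve of $p$. We keep our structures in each of the four coordinate frames obtained by quarter turns.

The four rotated cones cover the plane, so the unit disk is the intersection of the four rotated copies of $E$. Hence (c) holds exactly when $q$ is on or above the highest curve in all four frames.

For (d), use a grid of side $1/10$. Keep the nonempty cells in a search tree, with separate structures for the sites of each cell. Only $O(1)$ cells can contain a site within distance 1 of $q$. Consider one such nonempty cell, with center $o$.

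If $|q-o|\le 1/2$, the answer is yes. Otherwise, for every site $p$ in the cell, the directions of $q-p$ and $q-o$ differ by less than $15^\circ$. Choose a frame in which $q-o$ is within $45^\circ$ of straight down. Every $q-p$ then lies in the cone. So the cell has a site within distance 1 of $q$ exactly when $q$ is on or above its lowest curve. ∎

## 6 Open Problems and Conjectures

Problem 1 can be used to sort, so in the algebraic computation tree model some operation must take $\Omega(\log n)$ time. Our update bound misses this because each binary level sends a constant number of changes per update to a pool, and each change costs about $\log\log n$. We expect that this loss can be avoided.

**Conjecture 1.** *Problem 1 has a deterministic linear-space solution with $O(\log n)$ worst-case time per operation.*

Because the hull is implicit, our structure does not support every query that [OvL81] does.

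**Open Problem 2.** *Can the intersection of the hull with a query line, or the area of the hull, be reported in $O(\log n)$ time with nearly logarithmic worst-case updates?*

Finally, unrestricted Voronoi queries ask for the lowest of a set of planes. There a bridge becomes a curve, and a single plane can conflict with a long stretch of it. An update then no longer changes only a constant number of short lists per level.

**Open Problem 3.** *Can nearest- and farthest-neighbor queries in the plane be answered in $O(\log n)$ time with nearly logarithmic worst-case updates?*
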